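\documentclass[12pt]{article}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\mad}{mad}

\title{The density threshold for coloring bounded-degree graphs of large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
By a theorem of Kostochka and Yancey, a graph is $3$-colorable if all its subgraphs have fewer than
about $5/3$ edges per vertex. We show that for graphs of bounded degree and large girth the right
constant is $2$. More generally, for $k\ge 3$, every graph with maximum average degree at most $2k-2$
whose girth is large in terms of its maximum degree is $k$-colorable, and even DP-$k$-colorable.
Thus these graphs obey the bound that Alon and Tarsi proved for list coloring of bipartite graphs.
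The number $2k-2$ is best possible for every $k$, and the girth has to depend on the maximum degree.
\end{abstract}

\section{Introduction}

All our graphs are finite and simple. The \emph{girth} of a graph $G$ is the least length of a cycle
in $G$. The \emph{maximum average degree} $\mad(G)$ is the maximum of $2|E(H)|/|V(H)|$ over the
nonempty subgraphs $H$ of $G$. A \emph{$k$-critical} graph is a minimal graph of chromatic number $k$.

Suppose that each vertex of $G$ has its own set of $k$ colors and each edge carries a bijection between
the sets at its ends. If one can always pick a color at each vertex so that no edge matches the two
colors picked at its ends, then $G$ is \emph{DP-$k$-colorable}~\cite{DP}. Such a graph is
\emph{$k$-choosable}, that is, properly colorable from any lists of size $k$. In particular, it is
$k$-colorable.

Kostochka and Yancey found the sharp density condition for $3$-colorability.

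\begin{theorem}[\cite{KY}]\label{thm-ky}
Every $4$-critical graph on $n$ vertices has at least $(5n-2)/3$ edges.
\end{theorem}

They deduced Gr\"otzsch's Theorem from this bound, and Borodin, Kostochka, Lidick\'y and
Yancey~\cite{BKLY} deduced several of its extensions. These proofs first dispose of short faces and then
count edges. So it is natural to ask how many edges can be allowed when there are no short cycles at all.

For three colors, the known answers stay close to $5/3$ edges per vertex. Liu and Postle~\cite{LP}
raised the bound in Theorem~\ref{thm-ky} to $(5n+2)/3$ for girth at least five, and Moore and
Smith-Roberge~\cite{MS} extended this to triangle-free graphs. Postle showed that for girth at least five
the coefficient $5/3$ can be increased by some positive constant, see~\cite[Section~6]{LP}. For many
colors, Kostochka and Stiebitz~\cite{KS} proved that a triangle-free graph that is not $k$-colorable has
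maximum average degree at least $2k-o(k)$. In the other direction, sparse graphs of large girth and
chromatic number were constructed by Kostochka and Ne\v{s}et\v{r}il~\cite{KN} and by Alon, Kostochka,
Reiniger, West and Zhu.

\begin{theorem}[\cite{AKRWZ}]\label{thm-akrwz}
For all $k\ge 2$ and $g$, some graph $G$ with girth at least $g$ and $\mad(G)\le 2k-2$ is not
$k$-colorable.
\end{theorem}

The degrees in these examples grow rapidly with $g$. Our main result is that no examples of bounded
degree exist when $k\ge3$.

\begin{theorem}\label{thm-main}
For all integers $k\ge 3$ and $\Delta$ there is $g$ such that every graph $G$ with maximum degree at most
$\Delta$, girth at least $g$ and $\mad(G)\le 2k-2$ is $k$-colorable. Moreover, $G$ is DP-$k$-colorable.
\end{theorem}

Alon and Tarsi~\cite{AT} proved that bipartite graphs with $\mad(G)\le 2k-2$ are $k$-choosable.
Theorem~\ref{thm-main} gives the same conclusion with large girth in place of bipartiteness. It is sharp
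already for ordinary coloring.

\begin{theorem}\label{thm-tight}
For all $k\ge 3$ and $\varepsilon>0$ there is $\Delta$ such that for every $g$, some graph $G$ with
maximum degree at most $\Delta$, girth at least $g$ and $\mad(G)\le 2k-2+\varepsilon$ is not
$k$-colorable.
\end{theorem}

These two theorems and the odd cycles give the exact answer at every density.

\begin{corollary}\label{cor-exact}
Let $m>2$ be real, let $\Delta$ be sufficiently large in terms of $m$, and let $g$ be sufficiently large
in terms of $m$ and $\Delta$. Then the largest chromatic number of a graph $G$ with $\mad(G)\le m$,
maximum degree at most $\Delta$ and girth at least $g$ is $\lceil m/2\rceil+1$. The same holds for list
coloring and DP-coloring.
\end{corollary}

For instance, a union of two forests is $3$-colorable if its girth is large in terms of its maximum degree.

Theorem~\ref{thm-main} should also be compared with the bounds for large girth that use only the maximum
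degree, such as $\Delta/2+2$ by Kostochka~\cite{K78} and $(1+o(1))\Delta/\ln\Delta$ by Kim~\cite{Kim}.
It implies that $4$-regular graphs of large girth are $3$-colorable, contrary to the degree four case of a
conjecture of Gr\"unbaum~\cite{Gr}. But the number of colors in Theorem~\ref{thm-main} does not depend on
$\Delta$: three colors suffice even if $G$ contains large balls in which every degree is $1000$.

The proof starts from an orientation with out-degrees $k-1$. The color of each vertex changes in time so as
to avoid the colors of its out-neighbors. The main point is that a rule of this kind can turn $k-1$
independent random walks on the colors into one more random walk of the same speed (Lemma~\ref{lem-walk}).
This is reminiscent of Burke's theorem on queues~\cite{Burke}; walks that avoid each other were studied in
a different setting by Angel et al.~\cite{AHMWW}. We obtain a coloring with few errors, in which the need
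to recolor spreads at exactly the critical rate. A local modification makes it subcritical, and then the
Lov\'asz Local Lemma keeps it from going around any cycle.

Our bound on $g$ is enormous. We also do not settle whether $g$ can be made independent of $\Delta$ when
$\mad(G)\le 2k-2-\varepsilon$. Likewise, for $4$-critical graphs of bounded degree and large girth we find
a subgraph with more than two edges per vertex, but no such bound for the whole graph.

We prove Theorem~\ref{thm-main} in Section~\ref{sec-proofs}. In Section~\ref{sec-tight} we prove
Theorem~\ref{thm-tight} and check that the other hypotheses are needed.

\section{Proofs}\label{sec-proofs}

Let $d=k-1\ge 2$ and let $[k]=\{1,\dots,k\}$ be the set of colors. A \emph{$j$-walk} is the
continuous-time Markov chain on the $j$-subsets of $[k]$ in which each element is replaced by each
non-element at rate $1$. All trajectories are right-continuous. A \emph{walk} is a $1$-walk, viewed as a
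single color. Equivalently, a walk is resampled uniformly from $[k]$ at rate $k$.

Let $W_1,\dots,W_d$ be independent walks that start at fixed distinct colors. We define sets
$A_1(t),\dots,A_d(t)$ with $|A_j|=j$ and $A_{j+1}\supseteq A_j\cup\{W_{j+1}\}$. Let $A_1=\{W_1\}$ and
$A_{j+1}(0)=A_j(0)\cup\{W_{j+1}(0)\}$. The set $A_{j+1}$ changes only when $A_j$ or $W_{j+1}$ acquires a
color $c\notin A_{j+1}$. Then it gains $c$ and loses one color, as follows. If $A_j$ has just replaced a
color $a\ne W_{j+1}$ by $c$, then $A_{j+1}$ loses $a$. Otherwise it loses the color that was in
$A_{j+1}\setminus A_j$ before the move.

Let $X(t)$ be the color missing from $A_d(t)$. We call $X$ the \emph{evader} of $W_1,\dots,W_d$. It differs
from every $W_i$ at all times, and it jumps exactly when some $W_i$ jumps onto it. Let $\sigma_i(t)$ be the
color to which $X$ would jump if $W_i$ now jumped onto $X(t)$. Then $\sigma_i(t)$ differs from $X(t)$ and
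from $W_j(t)$ for all $j\ne i$.

\begin{lemma}\label{lem-walk}
The evader $X$ is a walk. Moreover, for every time $t$ and color $c$,
\[ \sum_{i=1}^d \Pr\bigl(\sigma_i(t)=c \mid X|_{[0,t]}\bigr)\le 1 .\]
\end{lemma}

\begin{proof}
We show by induction that $A_j$ is a $j$-walk. Suppose that this holds for some $j<d$. Write $B=A_{j+1}$,
$\{y\}=B\setminus A_j$ and $z=W_{j+1}$. Since $A_j$ and $W_{j+1}$ are independent, $(B,y,z)$ is a Markov
chain. In the moves that preserve $B$, each of $y$ and $z$ jumps to each other color of $B$ at rate $1$.
For $a\in B$ and $c\notin B$, the moves that replace $a$ by $c$ in $B$ are the following, each of rate $1$:
\begin{itemize}
\item if $a\notin\{y,z\}$, then $A_j$ replaces $a$ by $c$, and $(y,z)$ is unchanged;
\item if $a=y$, then $W_{j+1}$ jumps to $c$, and $(y,z)$ becomes $(c,c)$;
\item if $a=y\ne z$, then $A_j$ replaces $z$ by $c$, and $(y,z)$ becomes $(z,z)$.
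\end{itemize}
So $B$ replaces $a$ by $c$ at rate
\begin{equation}\label{eq-rate}
1+\mathbf 1[y=a]-\mathbf 1[z=a].
\end{equation}
In particular, the total rate at which $B$ changes does not depend on $(y,z)$.

We claim that, given the history of $B$, the pairs $(y,z)$ and $(z,y)$ have the same law. Initially $y=z$.
While $B$ is constant, $y$ and $z$ move by the same rule, and the absence of a jump of $B$ gives no
information on them. When $B$ replaces $a$ by $c$, the new law is proportional to the restriction of the
old law to the symmetric event $a\notin\{y,z\}$, plus some mass on the diagonal. This proves the claim.
Hence, given the history of $B$, the rate~\eqref{eq-rate} has mean $1$, and $B$ is a $(j+1)$-walk.

Thus $A_d$ is a $d$-walk and $X$ is a walk. Let $c\ne X(t)$. Given the whole state, $X$ jumps to $c$ at rate
$|\{i:\sigma_i(t)=c\}|$. Given only $X|_{[0,t]}$, it does so at rate $1$. So the sum in the lemma equals
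$1$. For $c=X(t)$ it equals $0$.
\end{proof}

Now let $G$ be as in Theorem~\ref{thm-main}. We treat ordinary coloring and return to DP-coloring at the
end. By Hakimi's theorem~\cite{Hak}, the inequality $\mad(G)\le 2d$ gives an orientation of $G$ with
out-degrees at most $d$. Take a $2d$-regular graph of girth at least $g$, see~\cite{ES}, with an Eulerian
orientation. As long as some vertex has out-degree less than $d$, add an arc from it to a new copy of this
graph. So we may assume that \emph{every out-degree equals $d$} and that the maximum degree is at most
$D=\Delta+2k$. A ball of radius $i$ has at most $D^{i+1}$ vertices.

The constants below depend only on $k$ and $D$, and $g$ is chosen last. Put $\tau=k^{-2}(4d)^{-24}$. Let
$0<\delta\le\tau$, to be fixed after Lemma~\ref{lem-open}. Choose $T\ge 1$ with $e^{-kT}\le\delta$, and let
$h=\delta/d$ and $R=\lceil T/h\rceil$.

Each vertex $v$ independently receives the following \emph{data}: a walk $X_v$ on the time interval
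$[-h,0]$ with a uniform starting color; uniformly random orderings $u_1,\dots,u_d$ of its out-neighbors and
$c_1,\dots,c_d$ of the colors other than $X_v(0)$; independent exponential times $t_{vu}$ of rate $k$, one
for each out-neighbor $u$; and a uniform \emph{label} in $[0,1]$. For $0\le t\le T$ let
\[ W_{vu_i}(t)=\begin{cases} c_i & \text{if } t<t_{vu_i},\\ X_{u_i}(t-h) & \text{otherwise,}\end{cases} \]
and let $X_v$ on $[0,T]$ be the evader of $W_{vu_1},\dots,W_{vu_d}$.

Because of the delay $h$, this is not circular. By induction on $j$, the process $X_v$ up to time
$\min\{jh,T\}$ is determined by the data of the vertices reachable from $v$ along at most $j$ arcs, and it
is a walk with uniform marginals. Indeed, since $g$ is large, the walks $X_{u_i}$ use disjoint data, and
none of them uses the data of $v$. At time $t_{vu_i}$ the process $W_{vu_i}$ is resampled uniformly, and
afterwards it moves as a walk. So, given $X_v|_{[-h,0]}$ and the two orderings, the $W_{vu_i}$ are
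independent walks starting at the $c_i$, and Lemma~\ref{lem-walk} applies.

Write $\varphi(v)=X_v(T)$ and $\omega(v,u)=W_{vu}(T)$, and let $\sigma(v,u_i)$ be the color $\sigma_i(T)$
for the evader $X_v$. For distinct out-neighbors $u,w$ of $v$ we have
\begin{equation}\label{eq-distinct}
\varphi(v)\ne\omega(v,u)\qquad\text{and}\qquad \sigma(v,u)\notin\{\varphi(v),\omega(v,w)\}.
\end{equation}
The ordering of the out-neighbors is independent of $(X_v,\sigma_1(T),\dots,\sigma_d(T))$. Hence
Lemma~\ref{lem-walk} gives, for every arc $vu$ and color $c$,
\begin{equation}\label{eq-key}
\Pr\bigl(\sigma(v,u)=c\mid X_v\bigr)\le 1/d .
\end{equation}
An arc $vu$ is \emph{faulty} if $t_{vu}>T$ or $X_u$ jumps during $(T-h,T]$. Each of these two events has
probability at most $\delta$. If $vu$ is not faulty, then $\omega(v,u)=\varphi(u)$. A vertex is \emph{sound}
if no arc leaving it is faulty.

Think of $\sigma(v,u)$ as a spare color that $v$ can take if $u$ is recolored with $\varphi(v)$. We next
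find places where such a recoloring can be absorbed. A vertex $v$ is a \emph{stop} if its label is the
largest in the ball of radius $4$ around $v$, and there are an out-neighbor $u$ and distinct colors
$x,b\ne\varphi(v)$ such that:
\begin{itemize}
\item[(S1)] no in-neighbor $z$ of $v$ has $\varphi(z)=b$;
\item[(S2)] every out-neighbor $w\ne u$ of $v$ has $\varphi(w)\ne x$, and $\omega(w,p)\neq x$ for all
arcs $wp$;
\item[(S3)] for every such $w$ and every in-neighbor $v'\ne v$ of $w$, we have $\varphi(v')\ne x$,
$\omega(v',q)\ne\varphi(w)$ for all arcs $v'q$ with $q\ne w$, and $\varphi(z')\ne\varphi(w)$ for all arcs
$z'v'$.
\end{itemize}
For each stop $v$ fix such $u,x,b$, and call the vertices $w$ and $v'$ above \emph{shielded}. Distinct
stops are at distance at least $5$. We obtain $\psi$ from $\varphi$, and $s$ from $\sigma$, by the following
changes at each stop $v$, for all $w$ and $v'$ as in (S2) and (S3):
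\[ \psi(w)=x,\qquad s(w,\cdot)=s(v',\cdot)=\varphi(w),\qquad s(v,u)=b. \]
Also, let $s(v,w)$ be any color that $\psi$ uses neither on $v$ nor on its $d-1$ out-neighbors other
than $w$.

A directed path $zvu$ \emph{transmits} if $s(v,u)=\psi(z)$. It is \emph{aligned} if
$\sigma(v,u)=\varphi(z)$, and it is \emph{open} if it is aligned and $v$ is not a stop.

\begin{lemma}\label{lem-stop}
\emph{(a)} If $a$ is a sound vertex with distinct out-neighbors $p,q$, then $\psi(a)\ne\psi(p)$ and
$s(a,p)\notin\{\psi(a),\psi(q)\}$.

\emph{(b)} Let $yzvuu'$ be a directed path with $y,z,v$ sound. If $yzv$, $zvu$ and $vuu'$ all transmit, then
$zvu$ is open.
\end{lemma}

\begin{proof}
Within distance $3$ of a stop, $\psi$ differs from $\varphi$ only on the vertices $w$ of that stop.

(a) If $a$ is neither a stop nor shielded, then $s(a,\cdot)=\sigma(a,\cdot)$, and $\psi=\varphi$ on $a$ and
its out-neighbors, so~\eqref{eq-distinct} suffices. For a stop $v$ we use in addition that $x$, $b$ and
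$\varphi(v)$ are distinct. For a shielded vertex $w$ we use (S2), and for a shielded vertex $v'$ we use (S3)
and $\varphi(w)\ne x$.

(b) A transmitting path that starts at a sound vertex cannot have a shielded middle vertex. For a middle
vertex of type $w$ this holds by~\eqref{eq-distinct}, and for type $v'$ by (S3). So none of $z,v,u$ is
shielded, and $\psi(z)=\varphi(z)$. If $v$ were a stop, then $u$ would be its chosen out-neighbor, since the
others are shielded, and $s(v,u)=b\ne\psi(z)$ by (S1). So $v$ is not a stop, and
$\sigma(v,u)=s(v,u)=\varphi(z)$.
\end{proof}

Let $P=v_0v_1\dots v_\ell$ be a directed path. An index $j$ is aligned or open if $v_{j-1}v_jv_{j+1}$ is.
Given $\eta>0$, we call $P$ \emph{nearly open} if all but at most $8\eta\ell$ of the indices
$5,\dots,\ell-2$ are open. A \emph{side arc} at an inner vertex $v_j$ is an arc that leaves $v_j$ and is
not on $P$. We call $P$ \emph{clean} if the vertices within distance $R+5$ of $P$ induce a tree.

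Each of our estimates takes place in an induced subtree of $G$ that contains all the relevant data. In such
a tree, the \emph{branch} of an arc $vu$ is the component containing $u$ after this arc is deleted. No arc
of the tree leaves the branch. So the processes at vertices of the branch use only data from the branch,
while those outside depend on the branch only through $X_u|_{[-h,T-h]}$.

\begin{lemma}\label{lem-open}
There are $\eta\in(0,1)$, $\rho\in[1/2,1)$ and $\ell_0$, which depend on $k$ and $D$ but not on $\delta$
or $T$, such that every clean directed path $P$ of length $\ell\ge\ell_0$ satisfies
\begin{itemize}
\item[\emph{(a)}] $\Pr(P \text{ is nearly open})\le(\rho/d)^\ell$;
\item[\emph{(b)}] $\Pr(P\text{ has at least }\eta\ell\text{ faulty arcs})\le 2(2\delta^{\eta/2})^\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $P=v_0\dots v_\ell$. For every $I\subseteq\{1,\dots,\ell-1\}$,
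\begin{equation}\label{eq-aligned}
\Pr(\text{all } j\in I\text{ are aligned})\le d^{-|I|}.
\end{equation}
Indeed, let $j=\max I$, and condition on $X_{v_j}$ and on the data outside the branch of $v_{j-1}v_j$. This
determines $\varphi(v_{j-1})$ and which smaller indices are aligned. By~\eqref{eq-key}, the index $j$ is
then aligned with probability at most $1/d$, and induction gives~\eqref{eq-aligned}.

Call the multiples of $10$ in $\{5,\dots,\ell-2\}$ \emph{tests}. For large $\ell$ there are at least
$\ell/12$ of them. A test $j$ is \emph{calm} if, for every side arc $v_jw$, this arc is not faulty and $X_w$
is constant on $[T-\tau,T]$. These events are independent for different tests, and each fails with
probability at most $(d-1)(2\delta+d\tau)\le k^2\tau$. Hence
\begin{equation}\label{eq-calm}
\Pr(\text{at least }\ell/24\text{ tests are not calm})\le 2^\ell(k^2\tau)^{\ell/24}=(2d)^{-\ell}.
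\end{equation}

Now condition on the data of $v_0,\dots,v_{\ell-1}$ other than the labels, on $X_{v_\ell}$, and on $X_w$
for all out-neighbors $w\notin V(P)$ of $v_0,\dots,v_{\ell-1}$. This determines which indices are aligned
and which tests are calm. Let $j$ be a calm aligned test. Put $v=v_j$, $u=v_{j+1}$ and
$x=\sigma(v,u)=\varphi(v_{j-1})$, and choose a color $b\notin\{x,\varphi(v)\}$. By~\eqref{eq-distinct},
$x\ne\varphi(v)$ and $x\ne\varphi(w)$ for all side arcs $vw$. Consider the following events, where $w$ and
$v'$ range as in (S2) and (S3).
\begin{itemize}
\item[(E1)] The label of $v$ is the largest in the ball of radius $4$ around $v$.
\item[(E2)] $\omega(w,p)\ne x$ for all arcs $wp$.
\item[(E3)] $\omega(z,q)=b$ for all in-neighbors $z\ne v_{j-1}$ of $v$ and all arcs $zq$ with $q\ne v$;
$\omega(v',q)=x$ for all arcs $v'q$ with $q\ne w$; and $\omega(z',q)=\varphi(w)$ for all in-neighbors $z'$ of
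$v'$ and all arcs $z'q$ with $q\ne v'$.
\end{itemize}
Since $d\ge2$, each vertex $z$, $v'$ or $z'$ in (E3) has at least one such arc. So
by~\eqref{eq-distinct}, these events together make $v$ a stop.

Event (E1) has probability at least $D^{-5}$. For (E2), recall that $X_w$ is constant on $[T-\tau,T]$.
Given this and their earlier history, the processes $W_{wp}$ move during this interval as independent walks
on the $d$ colors other than $\varphi(w)$. So (E2) has conditional probability at least
$((1-e^{-d\tau})/2)^{d^2}$. Event (E3) concerns at most $D^4$ vertices $z,v',z'$. The requirement at each of
them uses its own data and data in the branches of the arcs listed. These sets of data are pairwise disjoint
and belong to vertices not reachable from $P$ in the tree. As $T\ge 1$, a walk is at a prescribed color at
time $T$ with probability at least $1/(2k)$. So (E3) has conditional probability at least $(2k)^{-dD^4}$.

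All these events, for one test or for different tests, are conditionally independent. Let $\gamma>0$ be the
product of the three lower bounds; it depends only on $k$ and $D$. If $P$ is nearly open, then its set $I$
of open indices in $\{5,\dots,\ell-2\}$ has size at least $\ell-6-8\eta\ell$. For $\eta\le 1/16$ there are at
most $2^{H(8\eta)\ell}$ possible sets $I$, where $H$ is the binary entropy function. Outside the event
in~\eqref{eq-calm}, $I$ contains at least $\ell/24-8\eta\ell$ calm tests, and none of them gives a stop.
By~\eqref{eq-aligned},
\[ \Pr(P\text{ is nearly open})\le (2d)^{-\ell}
 +d^{\,6-\ell}\Bigl(2^{H(8\eta)}\,d^{\,8\eta}\,(1-\gamma)^{1/24-8\eta}\Bigr)^{\ell}. \]
For small $\eta$ the last base is less than $1$, and (a) follows.

If $P$ has at least $\eta\ell$ faulty arcs, then at least $\eta\ell/2$ of them are faulty for the same one
of the two reasons. So for (b) it suffices to show that any $m$ given arcs of $P$ are all faulty for a given
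reason with probability at most $\delta^m$. For the first reason this holds by independence. For the second,
let $v_{j-1}v_j$ be the last of these arcs. The events for the earlier arcs are determined by
$X_{v_j}|_{[-h,T-h]}$ and the data outside its branch. Given these, $X_{v_j}$ jumps during $(T-h,T]$ with
probability at most $dh=\delta$, and we finish by induction.
\end{proof}

Define $\xi$ by $(d\xi)^{\eta/2}=1/(8dD^3)$. Choose an integer $L\ge\ell_0$ with $\eta L\ge2$,
$dL\le 2^L$ and $\rho^L\le\xi/4$, and fix
\[ \delta=\min\{\tau,\ \xi/(8Ld^L)\}. \]
This fixes $T$, $h$ and $R$ as well. Put $\lambda=\rho^{-1/2}$. For a positive integer $J$ let
$r=(J+2)L+R+5$ and $N=D^{2r+3}$. Choose first $J$ and then $g\ge 4r+4$ so large that
\begin{equation}\label{eq-choice}
d\lambda D^{-3LJ}\le\frac{\ln\lambda}{4N}\qquad\text{and}\qquad
\sum_{\ell\ge g/2}4(\ell+1)N\lambda\rho^{\ell/2}\le\frac{\ln\lambda}{4N}.
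\end{equation}

We now define sets of arcs that will contain all arcs entering recolored vertices. An \emph{$L$-path from
an arc $e$} is a directed path of length $L$ whose first arc is $e$. Let $U_0$ be the set of arcs from which
some $L$-path is nearly open or contains a faulty arc. Let $U_{i+1}$ consist of $U_0$ and the arcs from
which some $L$-path has at least $\eta L$ inner vertices with a side arc in $U_i$. Then
$U_0\subseteq U_1\subseteq\cdots$, and $U_0$ contains all faulty arcs.

Let $i\le J+1$. By induction, the event $vu\in U_i$ is determined by $t_{vu}$ and the data of the vertices
in the branch of $vu$ within distance $(i+1)L+R+5\le r$ of $v$. Here we use that only indices $j\ge5$ matter
for being nearly open. In particular, if the vertices within distance $r$ of a path induce a tree, then such
events for side arcs at different inner vertices of the path are independent. This applies to all
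$L$-paths, since $g\ge 4r+4$.

\begin{lemma}\label{lem-U}
Every arc $e$ satisfies $\Pr(e\in U_J)\le\xi$ and $\Pr(e\in U_{J+1}\setminus U_J)\le D^{-3LJ}$.
\end{lemma}

\begin{proof}
There are at most $d^L$ $L$-paths from $e$, and all are clean. By Lemma~\ref{lem-open}(a),
$\Pr(e\in U_0)\le\rho^L+2\delta Ld^L\le\xi/2$. If every arc is in $U_i$ with probability at most $\xi$, then
\[ \Pr(e\in U_{i+1})\le\xi/2+d^L2^L(d\xi)^{\eta L}\le\xi/2+2^{-L}\le\xi .\]
Let $p_i=\max_e\Pr(e\in U_{i+1}\setminus U_i)$. Suppose that $1\le i\le J$ and
$e\in U_{i+1}\setminus U_i$. Then some $L$-path from $e$ has a side arc in $U_i\setminus U_{i-1}$, and at
least $\eta L-1\ge\eta L/2$ other inner vertices with a side arc in $U_i$. Hence
\[ p_i\le d^L\cdot dL\,p_{i-1}\cdot 2^L(d\xi)^{\eta L/2}\le D^{-3L}p_{i-1}. \qedhere\]
\end{proof}

A \emph{near-cycle} is a directed path $P$ of length at least $g/2$ such that the ends of $P$ are at
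distance at most $2r+2$ in $G$, and the vertices within distance $r$ of $P$ induce a tree.

\begin{lemma}\label{lem-near}
Every directed cycle of $G$ contains a near-cycle.
\end{lemma}

\begin{proof}
List the vertices of the cycle periodically as $v_0,v_1,\dots$. Choose $i,j$ with $j-i>2r+1$ such that $v_i$
and $v_j$ are at distance at most $2r+1$ and, subject to this, $j-i$ is minimum. Then $j-i$ is at most the
length of the cycle, and $j-i+2r+1\ge g$. So $P=v_i\dots v_{j-1}$ is a path of length at least
$g-2r-2\ge g/2$ whose ends are at distance at most $2r+2$. Extend $P$ by breadth-first search to a tree on
the vertices within distance $r$ of $P$. A further edge between these vertices would join the subtrees of
two vertices of $P$, possibly equal, at distance at most $2r+1$ in $G$. By minimality, they are at distance
at most $2r+1$ along $P$. This gives a cycle of length at most $4r+2<g$, a contradiction.
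\end{proof}

\begin{lemma}\label{lem-lll}
With positive probability, $U_{J+1}=U_J$ and every near-cycle $P$, say of length $\ell$, has the following
properties: it is not nearly open, it has fewer than $\eta\ell$ faulty arcs, and it has fewer than
$\eta\ell$ inner vertices with a side arc in $U_J$.
\end{lemma}

\begin{proof}
For each arc $e$, take the bad event $e\in U_{J+1}\setminus U_J$, and let its \emph{support} be the tail
of $e$. For each near-cycle $P$, take the bad event that one of the three properties fails, with support
$V(P)$. By Lemmas~\ref{lem-open} and~\ref{lem-U}, and since $\delta\le d\xi$, the latter event has
probability at most
\[ (\rho/d)^\ell+2(2\delta^{\eta/2})^\ell+2^\ell(d\xi)^{\eta\ell}\le4(\rho/d)^\ell .\]
A vertex lies on at most $(\ell+1)Nd^\ell$ near-cycles $v_0\dots v_\ell$. Indeed, if it is $v_i$, then there
are at most $d^{\ell-i}$ choices for $v_i\dots v_\ell$, then at most $N$ for $v_0$, and then at most $d^i$
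for $v_0\dots v_i$.

For a bad event $E$ with support $S$ put $x(E)=\lambda^{|S|}\Pr(E)$. By Lemma~\ref{lem-U}
and~\eqref{eq-choice}, the sum of $x(E)$ over the events whose support contains a given vertex is at most
$(\ln\lambda)/(2N)\le 1/2$. Each bad event is determined by the data within distance $r$ of its support. So
$E$ is mutually independent of the bad events outside the set $\Gamma(E)$ of those whose supports come
within distance $2r$ of $S$. There are at most $N|S|$ vertices that close to $S$. Using
$1-x\ge e^{-2x}$ for $0\le x\le1/2$, we get
\[ x(E)\prod_{E'\in\Gamma(E)}(1-x(E'))\ge x(E)\lambda^{-|S|}=\Pr(E). \]
This is the hypothesis of the general Lov\'asz Local Lemma~\cite[Lemma~5.1.1]{AS}. So with positive
probability no bad event occurs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Fix an outcome as in Lemma~\ref{lem-lll} and write $U=U_J=U_{J+1}$. We declare arcs \emph{live} one at a
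time, starting with none. At any stage, a vertex $v$ is \emph{unsettled} if it is not sound or some arc
leaving it is live. It is \emph{wild} if it is not sound, or if it has distinct out-neighbors $u,w$ such
that $vu$ is live and $w$ is unsettled. An arc $zv$ may be declared live if $v$ is wild, or if $zvu$
transmits for some live arc $vu$. We continue as long as possible.

These properties persist once acquired, and the head of a live arc is unsettled. Hence an unsettled vertex
$v$ that is not wild has exactly one unsettled out-neighbor $u$. Moreover, $vu$ is live, and $zvu$ transmits
for every live arc $zv$. This yields the following at every stage.
\begin{itemize}
\item[$(*)$] If $P=v_0\dots v_\ell$ is a directed path, $v_1,\dots,v_\ell$ are unsettled, and at most
$2\eta\ell$ inner vertices are wild, then $P$ is nearly open.
\end{itemize}
Indeed, if $5\le j\le\ell-2$ and none of $v_{j-2},\dots,v_{j+1}$ is wild, then $j$ is open by
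Lemma~\ref{lem-stop}(b). Each wild vertex excludes at most four indices.

We claim that at every stage, all arcs with an unsettled head are in $U$. Initially only the vertices that
are not sound are unsettled, and the arcs entering them are in $U_0$. Each step makes at most one new vertex
$v_1$ unsettled. Suppose that the claim first fails at this step, for an arc $e=v_0v_1\notin U$. Since
$e\notin U_0$, all inner vertices of $L$-paths from $e$ are sound. So by following live arcs we find an
$L$-path $P=v_0\dots v_L$ with $v_1,\dots,v_L$ unsettled. A wild inner vertex of $P$ has two unsettled
out-neighbors, and thus a side arc with an unsettled head. This head is not $v_1$, as $g>L$, so the side arc
is in $U$. Since $e\notin U_{J+1}$, fewer than $\eta L$ inner vertices are wild. By $(*)$, $P$ is nearly
open and $e\in U_0$, a contradiction.

Now consider the final stage. Suppose that some directed cycle consists of unsettled vertices. By
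Lemma~\ref{lem-near} it contains a near-cycle $P$, say of length $\ell$. Every wild inner vertex of $P$ is
the tail of a faulty arc of $P$ or has a side arc in $U$. By Lemma~\ref{lem-lll} there are fewer than
$2\eta\ell$ such vertices. Then $P$ is nearly open by $(*)$, contrary to Lemma~\ref{lem-lll}.

So we can order the unsettled vertices so that each comes after its unsettled out-neighbors. Let
$f(v)=\psi(v)$ for all other vertices, and color the unsettled ones in this order. A wild vertex gets any
color that $f$ does not use on its $d=k-1$ out-neighbors. If $v$ is not wild and $u$ is its unsettled
out-neighbor, let $f(v)=\psi(v)$ if $f(u)\ne\psi(v)$, and $f(v)=s(v,u)$ otherwise. By
Lemma~\ref{lem-stop}(a), every arc with an unsettled tail is properly colored.

Consider any other arc $zv$. Then $z$ is sound, $f(z)=\psi(z)$, and $zv$ is not live. In particular, $v$ is
not wild. If $f(v)=\psi(v)$, then $f(v)\ne f(z)$ by Lemma~\ref{lem-stop}(a). Otherwise $f(v)=s(v,u)$ for a
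live arc $vu$, and $zvu$ does not transmit, so again $f(v)\ne f(z)$. Hence $f$ is a proper $k$-coloring.

For DP-coloring, put arbitrary bijections on the edges we added, and let each vertex read the colors of
nearby vertices through the bijections along the unique short paths to them. The construction of the walks
and the notions of faulty arcs, stops and open paths are invariant under renaming colors. Each probability
was estimated inside an induced tree, where the colors can be renamed so that all bijections are identities.
The construction of $f$ compares colors only across single edges. So the proof applies unchanged.
\end{proof}

\section{Tightness}\label{sec-tight}

Long odd cycles show that Theorem~\ref{thm-main} fails for $k=2$, and Theorem~\ref{thm-akrwz} shows that $g$
must depend on $\Delta$. It remains to prove that $2k-2$ cannot be increased. Our construction is layered, as
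is the construction of Descartes studied in~\cite{KN}. We keep the degrees bounded by the sampling and
deletion method of Erd\H{o}s~\cite{Er}.

\begin{lemma}\label{lem-sample}
For every integer $m\ge1$ and every $\alpha>0$ there is $M$ such that the following holds for all $\Delta$
and $g$. If $H$ has maximum degree at most $\Delta$ and its order $n$ is sufficiently large, then there is a
list of at most $Mn$ $m$-tuples of distinct vertices of $H$ such that:
\begin{itemize}
\item[\emph{(a)}] every vertex is in at most $m^2M^2$ tuples;
\item[\emph{(b)}] if $Y_1,\dots,Y_m\subseteq V(H)$ have size at least $\alpha n$, then at least $n$ tuples
lie in $Y_1\times\dots\times Y_m$;
\item[\emph{(c)}] adding, for each tuple, a new vertex adjacent to its entries creates no new cycle of
length less than $g$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $M=\lceil 8m/\alpha^m\rceil$ and choose $Mn$ tuples from $V(H)^m$ uniformly and independently. By the
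Chernoff bound, a product as in (b) contains fewer than $4n$ of them with probability at most $e^{-mn}$.
There are at most $2^{mn}$ such products, so with probability $1-o(1)$ each contains at least $4n$ tuples.

Delete every tuple with an entry that occurs in at least $m^2M^2$ other tuples. An entry occurs in at most
$mM$ other tuples on average, so by Markov's inequality the expected number of deleted tuples is at most $n$.
Also delete the tuples that have a repeated entry or whose new vertex lies on a cycle of length less
than $g$. A short cycle through $t$ new vertices requires $t$ disjoint pairs of entries, each at distance
less than $g$ in $H$. There are $O(n^t)$ ways to select the tuples and the positions of these entries, and
each succeeds with probability $O(n^{-t})$. So this step deletes $O(1)$ tuples on average. Thus with
probability at least $1/2$ we delete at most $3n$ tuples in total, and the lemma follows.
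\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-tight}]
Let $d=k-1$. We first show that for $1\le j\le d$ there are $\alpha_j>0$ and $\Delta_j$ with the following
property. For every $g$ there are arbitrarily large $d$-degenerate graphs $H$, with maximum degree at most
$\Delta_j$ and girth at least $g$, such that in every $k$-coloring of $H$ some $j$ colors are each used on at
least $\alpha_j|V(H)|$ vertices.

For $j=1$ take edgeless graphs and $\alpha_1=1/k$. Given such a graph $H$ on $n$ vertices for some $j<d$,
apply Lemma~\ref{lem-sample} with $m=j$ and $\alpha=\alpha_j$, and add the new vertices from (c). In any
$k$-coloring, at least $n$ new vertices are adjacent to all $j$ frequent colors of $H$. At least $n/k$ of them
share a further color. So we can take $\alpha_{j+1}=\min\{\alpha_j,1/k\}/(M+1)$ and
$\Delta_{j+1}=\Delta_j+j^2M^2$.

Now take $H$ for $j=d$ and an even number $t\ge 2/\varepsilon$. Apply Lemma~\ref{lem-sample} with
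$m=(d-1)t+2$ and $\alpha=\alpha_d$. For each tuple add a new path on $t$ vertices. Join every vertex of this
path to $d-1$ entries of the tuple and each end to one more entry, using every entry once. The maximum degree
of the resulting graph $G$ is bounded in terms of $k$ and $\varepsilon$. Contracting the new paths gives the
graph in (c), so $G$ has girth at least $g$.

Suppose that $G$ has a $k$-coloring, and let $1,\dots,d$ be frequent colors on $H$. By (b), there is a new
path in which every vertex is adjacent to the colors $1,\dots,d-1$ and both ends are also adjacent to the
color $d$. This path is colored alternately with $d$ and $k$, and both its ends have color $k$. As $t$ is
even, this is impossible.

Finally, let $F$ be a subgraph of $G$. If $F$ contains $i<t$ vertices of a new path, then at most $di$ edges
of $F$ meet them. If it contains all $t$ vertices, then at most $dt+1$ edges do. Since $H$ is $d$-degenerate,
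$|E(F)|\le(d+1/t)|V(F)|$. Hence $\mad(G)\le 2k-2+\varepsilon$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKRWZ} N.~Alon, A.~Kostochka, B.~Reiniger, D.~B. West and X.~Zhu.
Coloring, sparseness and girth. \emph{Israel J. Math.} 214 (2016), 315--331.

\bibitem{AS} N.~Alon and J.~H. Spencer. \emph{The Probabilistic Method}, 4th edition. Wiley, 2016.

\bibitem{AT} N.~Alon and M.~Tarsi. Colorings and orientations of graphs.
\emph{Combinatorica} 12 (1992), 125--134.

\bibitem{AHMWW} O.~Angel, A.~E. Holroyd, J.~Martin, D.~B. Wilson and P.~Winkler.
Avoidance coupling. \emph{Electron. Commun. Probab.} 18 (2013), no.~58.

\bibitem{BKLY} O.~V. Borodin, A.~V. Kostochka, B.~Lidick\'y and M.~Yancey.
Short proofs of coloring theorems on planar graphs. \emph{European J. Combin.} 36 (2014), 314--321.

\bibitem{Burke} P.~J. Burke. The output of a queuing system. \emph{Oper. Res.} 4 (1956), 699--704.

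\bibitem{DP} Z.~Dvo\v{r}\'ak and L.~Postle. Correspondence coloring and its application to list-coloring
planar graphs without cycles of lengths 4 to 8. \emph{J. Combin. Theory Ser. B} 129 (2018), 38--54.

\bibitem{Er} P.~Erd\H{o}s. Graph theory and probability. \emph{Canad. J. Math.} 11 (1959), 34--38.

\bibitem{ES} P.~Erd\H{o}s and H.~Sachs. Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl.
\emph{Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe} 12 (1963), 251--257.

\bibitem{Gr} B.~Gr\"unbaum. A problem in graph coloring. \emph{Amer. Math. Monthly} 77 (1970), 1088--1092.

\bibitem{Hak} S.~L. Hakimi. On the degrees of the vertices of a directed graph.
\emph{J. Franklin Inst.} 279 (1965), 290--308.

\bibitem{Kim} J.~H. Kim. On Brooks' theorem for sparse graphs.
\emph{Combin. Probab. Comput.} 4 (1995), 97--132.

\bibitem{K78} A.~V. Kostochka. Degree, girth and chromatic number. In \emph{Combinatorics (Keszthely, 1976)},
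Colloq. Math. Soc. J\'anos Bolyai 18, North-Holland, 1978, 679--696.

\bibitem{KN} A.~V. Kostochka and J.~Ne\v{s}et\v{r}il. Properties of Descartes' construction of triangle-free
graphs with high chromatic number. \emph{Combin. Probab. Comput.} 8 (1999), 467--472.

\bibitem{KS} A.~V. Kostochka and M.~Stiebitz. On the number of edges in colour-critical graphs and
hypergraphs. \emph{Combinatorica} 20 (2000), 521--530.

\bibitem{KY} A.~Kostochka and M.~Yancey. Ore's conjecture for $k=4$ and Gr\"otzsch's Theorem.
\emph{Combinatorica} 34 (2014), 323--329.

\bibitem{LP} C.-H. Liu and L.~Postle. On the minimum edge-density of 4-critical graphs of girth five.
\emph{J. Graph Theory} 86 (2017), 387--405. arXiv:1409.5295.

\bibitem{MS} B.~Moore and E.~Smith-Roberge. A density bound for triangle-free 4-critical graphs.
\emph{J. Graph Theory} 103 (2023), 66--111.

\end{thebibliography}

\end{document}
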